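\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{{\mathbb Z}}
\def\CC{\mathcal{CC}}
\def\A{\mathcal A}
\def\C{\mathcal C}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\H{\mathcal H}
\def\N{\mathcal N}
\def\T{\mathcal T}
\def\Y{\mathcal Y}
\def\hr{h_{\mathrm{red}}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Stab}{Stab}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\proofof}[1]{\par\medskip\noindent{\bf Proof of #1 } \ }
\newcommand{\done}{\hfill$\Box$\par\medskip}

\title[The proportion of non-pseudo-Anosov mapping classes]{The proportion of non-pseudo-Anosov mapping classes\\ decays at a rate set by curve stabilisers}
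\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix any finite generating set of the mapping class group of a closed surface. The proportion of elements of the ball of radius $R$ which fail to be pseudo-Anosov is known to decay exponentially with $R$. We prove that the exact rate is $\min\{h/2,\,h-\hr\}$, where $h$ is the growth rate of the group and $\hr$ is the largest growth rate of a curve stabiliser. Each term is the smaller one for some generating sets. When $\hr<h/2$, the number of non-pseudo-Anosov elements in a ball is, up to a bounded factor, the square root of the size of the ball. On the way we show that balls always have purely exponential growth. The results extend to finitely generated subgroups.
\end{abstract}

\maketitle

%======================================

\section{Non-pseudo-Anosovs in mapping class groups}\label{S:Intro}

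Let $\Sigma$ be a closed oriented surface of genus at least two, $\G$ its mapping class group, and $\Gamma$ the Cayley graph of $\G$ for an arbitrary finite symmetric generating set~$S$. We write $|g|$ for word length, $B(R)$ for the set of elements with $|g|\le R$, and $\N$ for the set of elements which are not pseudo-Anosov. The subject of this paper is how rare the elements of $\N$ are.

For random walks on $\Gamma$, Rivin~\cite{Rivin} and Maher~\cite{Maher} showed that the probability of landing in $\N$ tends to zero. For the proportion $|\N\cap B(R)|/|B(R)|$, progress was slower. Cumplido and Wiest~\cite{CW} proved that it stays bounded away from~$1$ for large $R$. Choi proved that it tends to zero faster than any power of $R$~\cite{ChoiWeak}, and then proved convergence to zero in subgroups~\cite{ChoiAH}. Exponential decay was obtained for special generating sets in \cite{ChoiExp,DMGZ}. The strongest result so far is that of Ding and Yang~\cite{DY}: for every generating set, and also in finitely generated non-elementary subgroups, the proportion is at most $C\lambda^R$ for some unspecified $\lambda<1$.

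We determine the rate. The \emph{growth rate} of a non-empty subset $U$ of $\G$ is
$$
\omega(U)=\limsup_{R\to\infty}\frac1R\log|U\cap B(R)|.
$$
Put $h=\omega(\G)$ and $\hr=\sup_\alpha\omega(\Stab(\alpha))$, where $\alpha$ ranges over all \emph{curves}, that is, isotopy classes of essential simple closed curves. Conjugate subgroups have the same growth rate, so $\hr$ is a maximum over the finitely many topological types of curves. The main result is the following.

\begin{corollary}\label{C:main}
For every finite generating set of $\G$,
$$
\lim_{R\to\infty}\ \frac1R\,\log\frac{|\N\cap B(R)|}{|B(R)|}\ =\ -\min\Big\{\frac h2,\ h-\hr\Big\}.
$$
If $\hr<h/2$, then there is a constant $C$ such that for all $R\ge0$
$$
C^{-1}\sqrt{|B(R)|}\ \le\ |\N\cap B(R)|\ \le\ C\sqrt{|B(R)|}.
$$
The lower bound holds without the hypothesis $\hr<h/2$.
\end{corollary}

Both terms in the minimum are needed: every generating set can be enlarged to one with $\hr<h/2$, and also to one with $\hr>h/2$ (Proposition~\ref{P:both}). In view of the formula, the theorem of Ding and Yang amounts to the inequality $\hr<h$. We neither use nor reprove that inequality. The exponent $h/2$ is familiar as the growth rate of a conjugacy class in a hyperbolic group~\cite{PP}, or of the conjugacy class of a strongly contracting element~\cite{ACT}. The work lies in the upper bound.

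Corollary~\ref{C:main} will follow from two technical results. Let $d$ be the metric of the curve graph $\CC$ of $\Sigma$, fix a vertex $o$, and put $\|g\|=d(o,go)$.

\begin{theorem}[Growth of slow elements]\label{T:slow}
$$
\lim_{\eps\to0^+}\ \omega\big(\{g \ | \ \|g\|\le\eps|g|\}\big)\ =\ \hr .
$$
\end{theorem}

That this limit is smaller than $h$ is the central estimate of~\cite{DY}. To compute it, we use subsurface projections to show that a word geodesic which moves slowly in $\CC$ spends a definite part of its time on long segments which almost fix a curve.

\begin{theorem}[Purely exponential growth]\label{T:product}
There are a finite set $\F$ of group elements and a constant $C$ such that $|U\F V|\ge|U|\,|V|/C$ for all finite subsets $U,V$ of the group. Consequently, for every finite generating set there is a constant $C'$ such that $e^{hR}\le|B(R)|\le C'e^{hR}$ for all integers $R\ge0$.
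\end{theorem}

The second assertion answers \cite[Question~1.7]{ChoiAH}; an upper bound with an extra polynomial factor is given in~\cite{DYtrack}. The main idea of our proof is the count of ``forbidden'' words by which Fujiwara and Sela bound growth rates from below \cite{FS,Fujiwara}. The proof works in every acylindrically hyperbolic group (Remark~\ref{R:AH}).

%======================================

\section{Proofs}\label{S:Proofs}

To avoid repeating the arguments in Section~\ref{S:Sub}, we work from the start in a finitely generated subgroup $\H$ of $\G$ which contains two independent pseudo-Anosov elements and infinitely many non-pseudo-Anosov ones. Section~\ref{S:Intro} is the case $\H=\G$. From now on $S$ generates $\H$, and $\Gamma$, $|g|$, $B(R)$, $\N$, $\omega$, $h$, $\Stab$ and $\hr$ all refer to~$\H$. We write $|g|_\G$ for the word length in some fixed finite generating set of~$\G$.

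Fix $\Lambda\ge1$ with $\|g\|\le\Lambda|g|$ for all $g\in\H$. A factorisation $g=v_1\cdots v_m$ is \emph{geodesic} if $|g|=\sum|v_i|$. For $s>0$, the series $\sum_{g\in U}e^{-s|g|}$ converges if $s>\omega(U)$ and diverges if $s<\omega(U)$.

The graph $\CC$ is hyperbolic~\cite{MM1}. Fix $\delta\ge1$ such that Gromov products satisfy $(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-\delta$. For a geodesic $J$ from $x$ to $y$, parametrised by $[0,d(x,y)]$, put $\pi_J(z)=(y|z)_x$. This function is $1$-Lipschitz, and $\pi_J(J(t))=t$. Let $\tau(g)=\lim\|g^n\|/n$; it vanishes on $\N$. We use the following standard facts, in which $D$ is an integer depending only on $\delta$.
\begin{itemize}
\item[(H1)] If $z,z'$ are vertices and $\pi_J(z)+D\le t\le\pi_J(z')-D$, then every geodesic $[z,z']$ has a vertex within $D$ of $J(t)$.
\item[(H2)] The set $\pi_J([z,z'])$ lies within $D$ of the interval between $\pi_J(z)$ and $\pi_J(z')$.
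\item[(H3)] $(gx|g^{-1}x)_x\ge\frac12\big(d(x,gx)-\tau(g)\big)-\delta$ for all $g$ and $x$.
\end{itemize}

We also need two theorems. The first is the acylindricity of the action on $\CC$~\cite{Bowditch}; to obtain the form below, note that if $k_1,k_2$ are two solutions, then $k_1^{-1}k_2$ moves $p'$ and $q'$ by at most $2r$.

\begin{theorem}[Bowditch]\label{T:Bowditch}
For every $r$ there is an integer $\rho(r)$ with the following property. If $p,q,p',q'$ are vertices of $\CC$ with $d(p',q')\ge\rho(r)$, then only finitely many $k\in\G$ satisfy $d(kp',p)\le r$ and $d(kq',q)\le r$.
\end{theorem}

The second is a special case of \cite[Lemma~25]{Olshanskii}, which is restated in \cite[Section~3]{OsinSC}. Say that two geodesics \emph{run together for length $a$} if they have subsegments of length at least $a$ whose endpoints, suitably paired, are within $D$ of each other.

\begin{theorem}[Ol'shanskii]\label{T:Ol}
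If $D$ is large enough in terms of $\delta$, then the following holds for all $a\ge D$. Divide the sides of a geodesic $r$-gon into two classes, of total lengths $\sigma_1$ and $\sigma_2$; the second class may be empty. If no two sides in the first class run together for length $a$, then $\sigma_1\le10^3(ar+\sigma_2)$.
\end{theorem}

\proofof{Theorem~\ref{T:slow}} There are four lemmas, followed by a counting argument. The first lemma is a variant of arguments in \cite{Sisto,ChoiAH}. Given a geodesic $J$ between vertices of $\CC$, we say that a path in $\Gamma$ from $u$ to $v$ \emph{covers} an interval $I$ if $I$ lies between $\pi_J(uo)$ and $\pi_J(vo)$.

\begin{lemma}\label{L:meet}
For every $\eps>0$ there is $K\ge1$ with the following property. If two paths $\gamma,\gamma'$ in $\Gamma$ of length at most $n$ both cover an interval $I$ of length at least $\eps n+K$, then there are vertices $u\in\gamma$ and $u'\in\gamma'$ with $|u^{-1}u'|\le K$ and $d(uo,J(I))\le K$.
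\end{lemma}

\proofof{Lemma~\ref{L:meet}} Put $R_0=\rho(2D)+2D$ and $R_1=R_0+2D+1$. Take an integer $L\ge2R_1/\eps$, and require $K\ge5R_1$. Choose a geodesic $[o,bo]$ for each $b\in B(L)$, and let $P$ be the finite set of all their vertices.

Cut both paths into blocks of length at most $L$, using at most $2n/L+4$ cut vertices in all, endpoints included. The values $\pi_J(vo)$ at the cut vertices $v$ divide $I$ into at most $2n/L+5$ intervals. One of these has length at least $R_1$, so it contains $[t-D,t+R_0+D]$ for some integer $t$. It is covered by a single block of $\gamma$ and by a single block of $\gamma'$. Let $u$ and $u'$ be the initial vertices of these blocks.

By (H1) there are $p,q,p',q'\in P$ such that $up$ and $u'p'$ are within $D$ of $J(t)$, while $uq$ and $u'q'$ are within $D$ of $J(t+R_0)$. Thus $d(p',q')\ge\rho(2D)$, and $k=u^{-1}u'$ satisfies $d(kp',p)\le2D$ and $d(kq',q)\le2D$. By Theorem~\ref{T:Bowditch}, $k$ lies in a finite subset of $\H$ which depends only on $L$. Also $d(uo,J(t))\le\Lambda L+D$. So any large enough $K$ will do. \done

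The next lemma is a version, in the curve graph, of the ``anchored length estimate'' which Ding and Yang~\cite{DY} prove in a projection complex.

\begin{lemma}\label{L:sum}
For every $\eps>0$ there is $C$ such that every geodesic factorisation $g=v_1\cdots v_m$ satisfies
$$
\sum_i\|v_i\|\ \le\ 10^3\|g\|+\eps|g|+Cm .
$$
\end{lemma}

\proofof{Lemma~\ref{L:sum}} Let $K$ be given by Lemma~\ref{L:meet} for $\eps'=\eps/2000$. Take an integer $L$ so large that $a=\eps'L+K+4D+6\Lambda K$ is at most $2\eps'L$. Choose a geodesic in $\Gamma$ from $1$ to $g$ through the points $v_1\cdots v_i$, and cut it into at most $|g|/L+1$ blocks of length at most $L$. A block from $u$ to $v$ gives a \emph{side} $[uo,vo]$. These sides and $[go,o]$ form a polygon.

Suppose that the sides of two different blocks $\gamma,\gamma'$ run together for length $a$, and let $J$ be the side of $\gamma$. By (H2), both blocks cover an interval of length $a-4D$. Remove $3\Lambda K$ from each end of it, to get an interval $I$ of length $\eps'L+K$. Let $u\in\gamma$ and $u'\in\gamma'$ be given by Lemma~\ref{L:meet}. The two blocks lie on one geodesic, so an endpoint of $\gamma$ lies between $u$ and $u'$, and is within $K$ of $u$. Hence $J(I)$ comes within $(\Lambda+1)K<3\Lambda K$ of an endpoint of $J$, which is absurd.

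By Theorem~\ref{T:Ol}, the sides of the blocks have total length at most
$$
10^3\big(a(|g|/L+2)+\|g\|\big)\ \le\ 10^3\|g\|+\eps|g|+2000a .
$$
Each $v_i$ consists of whole blocks and at most two partial blocks, so we can take $C=2000a+2\Lambda L$. \done

We now recall some facts on subsurface projections. A \emph{domain} is an isotopy class of connected essential proper subsurfaces other than pairs of pants; annuli are allowed. A curve \emph{cuts} a domain $Y$ if its projection to the curve graph of $Y$ is non-empty, as happens whenever it crosses $\partial Y$. Two domains \emph{overlap} if the boundary of each cuts the other. We write $d_Y(\cdot,\cdot)$ for the diameter of the union of two projections. Fix a complete clean marking $\mu$ having $o$ as a base curve; in an argument of $d_Y$, an element $g$ stands for $g\mu$. There is a constant $M\ge1$ with the following properties.
\begin{itemize}
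\item[(P1)] The projection of a multicurve has diameter at most $M$, and $d_Y(g,g')\le M$ whenever $|g^{-1}g'|\le1$ \cite[Section~2]{MM2}.
\item[(P2)] If all vertices of a geodesic in $\CC$ cut $Y$, then its projection has diameter at most $M$ \cite[Theorem~3.1]{MM2}.
\item[(P3)] If $Y$ and $Z$ overlap, then $\min\{d_Y(\partial Z,g),d_Z(\partial Y,g)\}\le M$ for all $g$ \cite[Theorem~4.3]{Behrstock}.
\item[(P4)] A family of pairwise non-overlapping domains has at most $M$ members. (Their boundaries form a multicurve.)
\item[(P5)] For every large enough $A$ there is $C_A$ such that, for all $g\in\G$, only finitely many domains satisfy $d_Y(1,g)\ge A$, and
$$
|g|_\G\ \le\ C_A\Big(1+\|g\|+\sum_{Y\,:\,d_Y(1,g)\ge A}d_Y(1,g)\Big).
$$
This is part of the distance formula \cite[Theorem~6.12]{MM2}.
\end{itemize}

For $\eta,\kappa>0$, call $g\in\H$ an \emph{$(\eta,\kappa)$-element} if $|g|_\G\ge\eta|g|$ and $\|g\|+1\le\kappa|g|$.

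\begin{lemma}\label{L:curves}
For every $\eta>0$ there are $c_0,\kappa_0\in(0,1)$ and a finite set of curves $\C$ with the following property. Let $1=g_0,g_1,\dots,g_n=g$ be a geodesic in $\Gamma$ ending at an $(\eta,\kappa_0)$-element. Then there are a set $\T\subset\{1,\dots,n\}$ with $|\T|\ge c_0n$, curves $\alpha_t\in g_t\C$ for $t\in\T$, and a partition of $\T$ into at most $\|g\|+1$ runs of consecutive elements of $\T$, such that the curves $\alpha_t$ of any one run do not fill $\Sigma$.
\end{lemma}

\proofof{Lemma~\ref{L:curves}} Fix $A\ge5M$ large enough for (P5), and take $\kappa_0\le\eta/(2C_{3A})$. Put $\phi_Y(t)=d_Y(g_0,g_t)$. By (P1), $\phi_Y(0)\le M$, and $\phi_Y$ changes by at most $M$ at each step. Let $\Y$ be the set of domains with $\phi_Y(n)\ge3A$. By (P5),
\begin{equation}\label{E:mass}
\sum_{Y\in\Y}\phi_Y(n)\ \ge\ \frac{\eta n}{2C_{3A}} .
\end{equation}

\emph{Step 1: few domains are active at once.} Call $Y\in\Y$ \emph{active} at time $t$ if $d_Y(g_0,g_t)$ and $d_Y(g_t,g_n)$ both exceed $2M$. Suppose that overlapping domains $Y,Z\in\Y$ are active at time $t$. By (P3) we may assume $d_Y(\partial Z,g_t)\le M$. Then $d_Y(\partial Z,g_0)$ and $d_Y(\partial Z,g_n)$ exceed $M$, and two more applications of (P3) give $d_Z(g_0,g_n)\le2M$, a contradiction. By (P4), at most $M$ domains are active at any time.

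\emph{Step 2: many crossings are quick.} A \emph{crossing} is a pair $(Y,j)$, where $Y\in\Y$ and $j$ is an integer with $1\le j\le\phi_Y(n)/A-2$. Each $Y\in\Y$ has at least $\phi_Y(n)/(4A)$ crossings. By \eqref{E:mass} there are at least $c_1n$ crossings, where $c_1=\eta/(8AC_{3A})$.

The \emph{end} of a crossing is the first time $t^+$ with $\phi_Y(t^+)\ge(j+1)A$. Its \emph{start} is the last time $t^-<t^+$ with $\phi_Y(t^-)\le jA$. We have $jA<\phi_Y(t)<(j+1)A$ for $t^-<t<t^+$, and $\phi_Y(t^+)<(j+1)A+M$. Therefore $Y$ is active for $t^-<t\le t^+$. Moreover, different crossings of the same domain have different ends and disjoint sets of intermediate times. By Step~1, at most $M$ crossings share an end, and
$$
\sum_{\text{crossings}}(t^+-t^--1)\ \le\ Mn .
$$
So at least $c_1n/2$ crossings satisfy $t^+-t^-\le L:=1+2M/c_1$. We call these \emph{quick}.

For a quick crossing we have $d_Y(g_{t^+},g_{t^-})\ge A$. Hence the domain $Y'=g_{t^+}^{-1}Y$ satisfies $d_{Y'}(1,k)\ge A$ for some $k\in B(L)$. By (P5), only finitely many domains $Y'$ have this property. Let $\C$ be the set of their boundary curves.

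\emph{Step 3: ordering the crossings.} Let $o=x_0,\dots,x_{\|g\|}=go$ be a geodesic in $\CC$. For $Y\in\Y$ we have $\phi_Y(n)>3M$, so by (P1) and (P2) some vertex $x_{i(Y)}$ does not cut~$Y$. This vertex is within distance $1$ of each component of $\partial Y$.

Suppose that $Y,Z\in\Y$ and $i(Z)\ge i(Y)+5$. Then $Y$ and $Z$ overlap. All the $x_i$ with $i\ge i(Z)$ cut $Y$, and $\partial Z\cup x_{i(Z)}$ is a multicurve, so $d_Y(\partial Z,g_n)\le3M$ by (P1) and (P2). In the same way $d_Z(\partial Y,g_0)\le3M$. Let $t$ be the end of a crossing of $Z$. Then $\phi_Z(t)>4M$, so $d_Z(\partial Y,g_t)>M$, and (P3) gives $d_Y(\partial Z,g_t)\le M$. Hence $\phi_Y(t)\ge\phi_Y(n)-4M>\phi_Y(n)-A$. It follows that every crossing of $Y$ ends no later than $t$.

Now keep only the quick crossings for which $i(Y)$ lies in the most frequent residue class modulo~$5$, and let $\T$ be the set of their ends. Then $|\T|\ge c_1n/(10M)$. For each $t\in\T$ choose one such crossing $(Y_t,j_t)$ ending at $t$, and a component $\alpha_t$ of $\partial Y_t$. By Step~2, $\alpha_t\in g_t\C$. By the preceding paragraph, the function $t\mapsto i(Y_t)$ is non-decreasing on $\T$. Take its level sets as the runs. The curves of a run all have zero intersection with one curve $x_i$, so they do not fill. \done

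The curve $x_i$ just used may be very complicated when seen from $g_t$. In the next lemma we find a substitute of bounded complexity, by comparing several scales.

\begin{lemma}\label{L:cheap}
For every $\eta>0$ there is $c\in(0,1)$ with the following property. For all $s>\hr$ and $\theta>0$ there are $\kappa>0$ and a set $\E\subset\H$ with $\sum_{w\in\E}e^{-s|w|}\le\theta$, such that every $(\eta,\kappa)$-element $g$ has a geodesic factorisation
$$
g=v_0w_1v_1\cdots w_mv_m\qquad\text{with }w_i\in\E\text{ and }\sum_i|w_i|\ge c|g| .
$$
\end{lemma}

\proofof{Lemma~\ref{L:cheap}} For a non-empty finite set of curves $\A$, let $F(\A)$ be the subsurface it fills: the smallest essential subsurface, possibly disconnected and taken up to isotopy, which contains these curves. If $\A$ does not fill $\Sigma$, then $\partial F(\A)$ is a non-empty multicurve. Strictly increasing chains of such subsurfaces have bounded length. So there is $p=p(\Sigma)$ such that every chain $\A_0\subset\dots\subset\A_p$ has an index $j<p$ with $F(\A_j)=F(\A_{j+1})$. Take $c_0,\kappa_0,\C$ from Lemma~\ref{L:curves}, and put $c=c_0/(4p)$.

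Given $s$ and $\theta$, we define integers $1=L_0,L_1,\dots,L_p$ inductively. Once $L_j$ is known, let $\C_j$ be the finite set of all boundary curves of the subsurfaces $F(\A)$ with $\A\subset B(L_j)\C$. The set of $w\in\H$ with $w\C_j\cap\C_j\ne\emptyset$ is a finite union of cosets of curve stabilisers, so the sum of $e^{-s|w|}$ over it converges. We can therefore choose a multiple $L_{j+1}\ge2/c$ of $L_j$ so large that the sum over
$$
\E_j=\{w\in\H \ | \ w\C_j\cap\C_j\ne\emptyset,\ |w|\ge cL_{j+1}/2\}
$$
is at most $\theta/p$. Put $\E=\E_0\cup\dots\cup\E_{p-1}$ and $\kappa=\min\{\kappa_0,1/L_p\}$.

Let $g$ be an $(\eta,\kappa)$-element of length $n$, and apply Lemma~\ref{L:curves} to a geodesic from $1$ to $g$. A \emph{$j$-cluster} is a non-empty intersection of a run with an interval $(kL_j,(k+1)L_j]$, where $k\in\Z$. The $j$-clusters partition $\T$ into sets of consecutive elements, and there are at most $n/L_j+1+\|g\|\le2n/L_j$ of them. For $t\in\T$, let $F_j(t)$ be the subsurface filled by the curves of the $j$-cluster containing $t$. The clusters containing $t$ increase with $j$, so $F_j(t)=F_{j+1}(t)$ for some $j<p$. Fix an index $j$ for which
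$$
\T'=\{t\in\T \ | \ F_j(t)=F_{j+1}(t)\}
$$
has at least $c_0n/p=4cn$ elements. The curves of the $j$-cluster of $t$ lie in $g_tB(L_j)\C$. Hence $\partial F_{j+1}(t)\subset g_t\C_j$ for every $t\in\T'$.

Call a $(j+1)$-cluster \emph{large} if it contains at least $cL_{j+1}$ elements of $\T'$. The other $(j+1)$-clusters contain at most $2cn$ elements of $\T'$ in total, so the large ones contain at least $2cn$. Consider a large cluster with $q$ elements of $\T'$, the first being $t$ and the last $t'$, and put $w=g_t^{-1}g_{t'}$. Then $|w|\ge q-1\ge q/2\ge cL_{j+1}/2$. If $\alpha$ is a boundary curve of $F_{j+1}(t)=F_{j+1}(t')$, then $w$ sends $g_{t'}^{-1}\alpha\in\C_j$ to $g_t^{-1}\alpha\in\C_j$. Thus $w\in\E_j$. The intervals $[t,t']$ coming from different large clusters are disjoint, and their total length is at least $cn$. They give the required factorisation. \done

We can now count. Define
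$$
\Theta(s,\beta)=\sum_{g\in\H}e^{-s|g|-\beta\|g\|},\qquad
h_0=\inf\{s>0 \ | \ \Theta(s,\beta)<\infty\text{ for some }\beta>0\}.
$$
Clearly $h_0\le h$. We claim that
\begin{equation}\label{E:h0}
h_0\le\hr .
\end{equation}
Suppose not, and make the following choices, in this order.
\begin{itemize}
\item Fix $s_1$ with $\hr<s_1<h_0$. Since $\G$ grows at most exponentially, there is $\eta>0$ such that the sum of $e^{-s_1|g|}$ over the elements with $|g|_\G<\eta|g|$ converges. Let $c$ be given by Lemma~\ref{L:cheap}.
\item Fix $s_2>h_0$ with $cs_1+(1-c)s_2<h_0$, and $\beta>0$ with $\Theta:=\Theta(s_2,\beta)<\infty$.
\item Fix $\eps>0$ with $s_3:=cs_1+(1-c)s_2+2\beta\eps<h_0$. Let $C$ be given by Lemma~\ref{L:sum}.
\item Let $\kappa$ and $\E$ be given by Lemma~\ref{L:cheap} for $s_1$ and $\theta=e^{-2\beta C}/(2\Theta)$. Decrease $\kappa$ so that $10^3\kappa\le\eps$.
\end{itemize}
Factorise an $(\eta,\kappa)$-element $g$ as in Lemma~\ref{L:cheap}. Lemma~\ref{L:sum} gives $\sum\|v_i\|\le2\eps|g|+C(2m+1)$. Since $s_1<s_2$ and $\sum|w_i|\ge c|g|$, we obtain
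$$
e^{-s_3|g|}\ \le\ e^{\beta C(2m+1)}\prod_{i=0}^me^{-s_2|v_i|-\beta\|v_i\|}\ \prod_{i=1}^me^{-s_1|w_i|} .
$$
So the sum of $e^{-s_3|g|}$ over all $(\eta,\kappa)$-elements is at most
$$
\sum_{m\ge0}e^{\beta C(2m+1)}\,\Theta^{m+1}\,\theta^m\ =\ 2e^{\beta C}\Theta .
$$
The sum of $e^{-s_3|g|}$ over the elements with $|g|_\G<\eta|g|$ converges too, because $s_3>s_1$. All remaining elements satisfy $\|g\|>\kappa|g|-1$, so the sum of $e^{-\beta'\|g\|}$ over them converges as soon as $\beta'\kappa>h$. Altogether $\Theta(s_3,\beta')<\infty$. This contradicts $s_3<h_0$, and proves~\eqref{E:h0}.

Now let $s>\hr$. By \eqref{E:h0} there is $\beta$ with $\Theta(s,\beta)<\infty$. For every $\eps>0$, the set $\{g \ | \ \|g\|\le\eps|g|\}$ then has growth rate at most $s+\beta\eps$. Conversely, elements of $\Stab(\alpha)$ satisfy $\|g\|\le2d(o,\alpha)$, so all but finitely many of them belong to this set. Theorem~\ref{T:slow} follows. \done

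\proofof{Theorem~\ref{T:product}} We abbreviate $(go|g'o)_o$ to $(g|g')$. We first construct connecting elements, as in Yang's extension lemma~\cite{Yang}. For later use we take them in $\N$.

Let $f\in\H$ be pseudo-Anosov, with attracting and repelling points $f^+,f^-$ in the boundary of $\CC$. The stabiliser of $f^-$ also fixes $f^+$ and contains $\langle f\rangle$ with finite index (see \cite[Proposition~6]{BF}), so it has only finitely many non-pseudo-Anosov elements. Hence there is $z\in\N$ with $zf^-\ne f^-$. The products $(f^{-k}|z^{\pm1}f^{-k})$ are bounded for $k\ge0$, and
$$
(f^k\,|\,f^kz^{\pm1}f^{-k})=\|f^k\|-(f^{-k}\,|\,z^{\pm1}f^{-k}).
$$
So $f^kz^{\pm1}f^{-k}o$ tends to $f^+$ as $k\to\infty$. The orbit $\H f^+$ is infinite; choose $y_1,\dots,y_4\in\H$ such that the points $y_if^+$ are distinct, and put $b_i=y_if^kzf^{-k}y_i^{-1}\in\N$. There is $D_1$, independent of $k$, with
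$$
(b_i^{\pm1}|b_j^{\pm1})\le D_1\qquad\text{for $i\ne j$ and all choices of signs.}
$$
Put $\Delta=4D_1+6\delta$, and fix an even integer $\ell\ge\max\{8(\Delta+\delta),\,2\rho(2\Delta+4\delta)\}$. Then fix $k$ so large that $\|b_i\|\ge\ell$ for all $i$, and let $\F=\{b_1,\dots,b_4\}$.

Say that an index $i$ \emph{suits} $v\in\H$ if $(v|b_i)$ and $(v|b_i^{-1})$ are at most $D_1+\delta$. By hyperbolicity, at most one index fails to suit a given $v$. Every index suits~$1$.

Suppose that $i$ suits both $u^{-1}$ and $v$. Then $\|ub_i\|\ge\|u\|+\|b_i\|-2(D_1+\delta)$, so $((ub_i)^{-1}|b_i^{-1})\ge\ell-D_1-\delta>D_1+2\delta$. Since $(b_i^{-1}|v)\le D_1+\delta$, hyperbolicity forces $((ub_i)^{-1}|v)\le D_1+2\delta$. Therefore
\begin{equation}\label{E:add}
\|ub_iv\|\ \ge\ \|u\|+\|b_i\|+\|v\|-\Delta ,
\end{equation}
and consequently
\begin{equation}\label{E:prod}
(u\,|\,ub_iv)\ge\|u\|-\Delta,\qquad(ub_i\,|\,ub_iv)\ge\|u\|+\ell-\Delta .
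\end{equation}

\begin{lemma}\label{L:level}
There is a finite symmetric set $\Phi\subset\H$, containing $1$, with the following property. Suppose that $i$ suits $u^{-1}$, that $j$ suits $u'^{-1}$, that $\|u\|=\|u'\|$, and that $(ub_i|u'b_j)\ge\|u\|+\ell/2$. Then $u^{-1}u'\in\Phi$. If moreover $u=u'$, then $i=j$.
\end{lemma}

\proofof{Lemma~\ref{L:level}} Fix geodesics $J_i$ from $o$ to $b_io$, and let $0\le t\le\ell/2$. Then $d(o,uJ_i(t))\le\|u\|+t$, and \eqref{E:add} with $v=1$ gives $(uJ_i(t)|ub_io)_o\ge\|u\|+t-\Delta$. The same holds for $u'$ and $j$. Hence $(uJ_i(t)|u'J_j(t))_o\ge\|u\|+t-\Delta-2\delta$, and so
$$
d(uJ_i(t),u'J_j(t))\le2\Delta+4\delta .
$$
Taking $t=0$ and $t=\ell/2$, we see from Theorem~\ref{T:Bowditch} that there are only finitely many possibilities for $u^{-1}u'$. Finally, if $i\ne j$, then $(ub_i|ub_j)\le\|u\|+(b_i|b_j)<\|u\|+\ell/2$. \done

Call a set $U\subset\H$ \emph{sparse} if the integers $\|u\|$, for $u\in U$, are all congruent modulo $2\ell$, and if $u^{-1}u'\notin\Phi$ for distinct $u,u'\in U$. Every finite set has a sparse subset containing at least a fraction $1/(2\ell|\Phi|)$ of its elements. Thus, after dividing the sizes of $U$ and $V$ by a bounded factor and renumbering the $b_i$, we may assume that $U$ is sparse and that the indices $1$ and $2$ suit all elements of $U^{-1}\cup V$. Under these assumptions we show that $|U\F V|\ge|U|\,|V|$.

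Call a pair $(u,i)\in U\times\{1,2\}$ \emph{blocked} if $(ub_i|w)\ge\|u\|+3\ell/4$ for some $w\in U$. We claim that at most $|U|$ pairs are blocked. For $w,w'\in U$, write $w'\prec w$ if $\|w'\|<\|w\|$ and $(w'|w)\ge\|w'\|-\Delta-\delta$. Let $(u,i)$ be blocked by $w_0$. Choose a chain $w_0\succ w_1\succ\dots\succ w_m$ in $U$, with $m\ge0$ as large as possible subject to $\|w_m\|>\|u\|$. The norms drop by at least $2\ell$ at each step, so induction on $q$ gives $(w_0|w_q)\ge\|w_q\|-\Delta-2\delta$. Since $\|w_m\|\ge\|u\|+2\ell$, it follows that
\begin{equation}\label{E:block}
(ub_i|w_m)\ \ge\ \|u\|+3\ell/4-\delta .
\end{equation}
Together with $(u|ub_i)\ge\|u\|-\Delta$, this shows that $u\prec w_m$. By the maximality of $m$, we have $\|u\|=\max\{\|w\| \ | \ w\in U,\ w\prec w_m\}$. So if another blocked pair $(u',j)$ leads to the same element $w_m$, then $\|u'\|=\|u\|$, and \eqref{E:block} gives $(ub_i|u'b_j)\ge\|u\|+\ell/2$. By Lemma~\ref{L:level} and sparseness, $(u',j)=(u,i)$. This proves the claim.

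Thus at least $|U|$ pairs are unblocked. Suppose that $ub_iv=u'b_jv'$, where $(u,i)$ and $(u',j)$ are unblocked and $v,v'\in V$. If $\|u\|<\|u'\|$, then $\|u'\|\ge\|u\|+2\ell$, and \eqref{E:prod} gives $(ub_i|u')\ge\|u\|+\ell-\Delta-\delta$. Then $u'$ blocks $(u,i)$, a contradiction. By symmetry $\|u\|=\|u'\|$. Now \eqref{E:prod} gives $(ub_i|u'b_j)\ge\|u\|+\ell-\Delta-\delta$, so $(u,i)=(u',j)$ by Lemma~\ref{L:level}, and $v=v'$. This proves the first assertion of the theorem.

Let $r=\max|b_i|$. We obtain
$$
|B(m)|\,|B(n)|\ \le\ C\,|B(m+n+r)|\ \le\ C'\,|B(m+n)|,\qquad C'=C\,|B(r)| .
$$
So the sequence $|B(n)|/C'$ is supermultiplicative, while $|B(n)|$ is submultiplicative. Fekete's lemma gives $e^{hn}\le|B(n)|\le C'e^{hn}$. \done

\proofof{Corollary~\ref{C:main}} We first conjugate elements of $\N$ to slow elements. A conjugacy shortening argument also appears in~\cite{DY}; for the sharp bound we need one which loses only an additive constant in length.

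\begin{lemma}\label{L:conj}
For every $\eps>0$ there is $C$ such that every $g\in\H$ can be written as $g=uvu^{-1}$, with $u,v\in\H$ and
$$
2|u|+|v|\le|g|+C,\qquad\|v\|\le\tau(g)+\eps|v|+C .
$$
\end{lemma}

\proofof{Lemma~\ref{L:conj}} Let $K$ be given by Lemma~\ref{L:meet} for $\eps/2$, and let $1=g_0,\dots,g_n=g$ be a geodesic in $\Gamma$. Call a pair $(i,j)$ \emph{matched} if $|g_j^{-1}gg_i|\le K$; for instance, $(0,n)$ is matched. Choose a matched pair with $m=|j-i|$ minimal, and put $k=g_j^{-1}gg_i$, $x=g_io$ and $y=g_jo$.

Let $u=g_{\min\{i,j\}}$ and $v=u^{-1}gu$. Then $v=(g_i^{-1}g_j)k$ if $i\le j$, and $v=k(g_i^{-1}g_j)$ otherwise. In both cases $m-K\le|v|\le m+K$ and $\|v\|\le d(x,y)+\Lambda K$. Since $g_i=g^{-1}g_jk$, we have $i\le n-j+K$. Hence $2|u|+|v|\le i+j+K\le n+2K$.

It remains to bound $d(x,y)$. Let $J$ be a geodesic from $x$ to $y$, and let $\gamma$ be the subpath between $g_i$ and $g_j$. Since $d(y,gx)\le\Lambda K$, we have $\pi_J(g^{-1}y)\le\Lambda K$, and by (H3)
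$$
\pi_J(g^{-1}x)\ \ge\ (gx|g^{-1}x)_x-\Lambda K\ \ge\ \tfrac12\big(d(x,y)-\tau(g)\big)-\delta-2\Lambda K .
$$
So $\gamma$ and $g^{-1}\gamma$ both cover the possibly empty interval
$$
I=\big[\,2\Lambda K,\ \tfrac12(d(x,y)-\tau(g))-\delta-4\Lambda K\,\big],
$$
and $J(I)$ is at distance more than $K$ from $x$ and from $y$. If $I$ had length at least $\eps m/2+K$, then Lemma~\ref{L:meet} would give a matched pair $(i',j')$, with both indices between $i$ and $j$, and with $i'\notin\{i,j\}$. This contradicts the minimality of $m$. Therefore $d(x,y)\le\tau(g)+\eps m+2\delta+14\Lambda K$, and the lemma follows. \done

\emph{The upper bound.} Let $s$ satisfy $s\ge h/2$ and $s>\hr$. By Theorem~\ref{T:slow} there is $\eps>0$ such that $\{v \ | \ \|v\|\le2\eps|v|\}$ has growth rate less than $s$. Take $C$ from Lemma~\ref{L:conj}, and let $V=\{v \ | \ \|v\|\le\eps|v|+C\}$. All but finitely many elements of $V$ lie in the previous set, so $\sum_{v\in V}e^{-s|v|}$ converges. Since $\tau$ vanishes on $\N$, Lemma~\ref{L:conj} and Theorem~\ref{T:product} give
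\begin{equation}\label{E:upper}
|\N\cap B(R)|\ \le\sum_{v\in V\cap B(R+C)}\Big|B\Big(\frac{R+C-|v|}{2}\Big)\Big|\ \le\ C'e^{s(R+C)}\sum_{v\in V}e^{-s|v|} .
\end{equation}
Thus $\omega(\N)\le\max\{h/2,\hr\}$. If $\hr<h/2$, we may take $s=h/2$, and then $|\N\cap B(R)|$ is at most a constant times $e^{hR/2}$.

\emph{The first lower bound.} We use the notation of the proof of Theorem~\ref{T:product}. There are an index $i$ and a sparse set $U\subset B(n)$ with $|U|\ge|B(n)|/(8\ell|\Phi|)$, such that $i$ suits all elements of $U^{-1}$. The elements $ub_iu^{-1}$, for $u\in U$, lie in $\N\cap B(2n+r)$. Suppose that $ub_iu^{-1}=u'b_iu'^{-1}$. By \eqref{E:add}, the norms $\|u\|$ and $\|u'\|$ differ by at most $\Delta$, so they are equal. Then \eqref{E:prod} and Lemma~\ref{L:level} give $u=u'$. Hence $|\N\cap B(2n+r)|\ge e^{hn}/(8\ell|\Phi|)$. As $1\in\N$, it follows that $|\N\cap B(R)|$ is at least a positive constant times $e^{hR/2}$ for all $R\ge0$.

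\emph{The second lower bound.} Each $\Stab(\alpha)$ is contained in $\N$, but we must check that its growth rate is a true limit. Behrstock and Minsky~\cite{BM} proved that $\G$ has the rapid decay property: there is a polynomial $Q$ such that $\|\psi*\psi'\|_2\le Q(n)\|\psi\|_2\|\psi'\|_2$ for finitely supported functions $\psi,\psi'$ on $\G$, whenever $\psi$ is supported on elements with $|g|_\G\le n$. After changing $Q$, this holds for $\psi$ supported on $B(n)$. As in~\cite{Sapir}, apply it to indicator functions. By the Cauchy--Schwarz inequality, $|UU'|\ge|U|\,|U'|/Q(n)^2$ for $U\subset B(n)$ and $U'$ finite. For $U=\Stab(\alpha)\cap B(n)$, iteration gives $|\Stab(\alpha)\cap B(kn)|\ge(|U|/Q(n)^2)^k$. Therefore, for every $n$,
$$
\liminf_{R\to\infty}\frac1R\log|\N\cap B(R)|\ \ge\ \frac1n\log\frac{|\Stab(\alpha)\cap B(n)|}{Q(n)^2} .
$$
Taking the upper limit in $n$ and the supremum in $\alpha$, we see that the left-hand side is at least $\hr$.

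The three bounds show that $\frac1R\log|\N\cap B(R)|$ converges to $\max\{h/2,\hr\}$. Since $|B(R)|$ is comparable to $e^{hR}$, all assertions of Corollary~\ref{C:main} follow. \done

\begin{remark}\label{R:tau}
Ding and Yang also show that $\{g \ | \ \tau(g)\le\eps|g|\}$ has growth rate less than $h$ for small $\eps$. As $\eps\to0$, this growth rate tends to $\max\{h/2,\hr\}$. Indeed, the set contains $\N$. Conversely, let $s>\max\{h/2,\hr\}$, and use \eqref{E:h0} to choose $\beta$ with $\Theta(s,\beta)<\infty$. For an element of the set lying in $B(R)$, Lemma~\ref{L:conj} gives $\|v\|\le2\eps R+O(1)$. Summing as in \eqref{E:upper}, we find $O(e^{(s+2\beta\eps)R})$ such elements.
\end{remark}

\begin{remark}\label{R:AH}
Theorem~\ref{T:product} holds for every finitely generated acylindrically hyperbolic group, for instance for $\mathrm{Out}(F_n)$ with $n\ge2$. Such a group has a non-elementary acylindrical action on a hyperbolic graph~\cite{OsinAH}. Take for $b_1,\dots,b_4$ high powers of four independent loxodromic elements; the rest of the proof is unchanged. Purely exponential growth is the hypothesis under which Ding and Yang~\cite{DY} prove that the conjugacy growth series of such a group is transcendental, so that hypothesis can be dropped.
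\end{remark}

%======================================

\section{Non-pseudo-Anosovs in subgroups of mapping class groups}\label{S:Sub}

Let $\H$ be a finitely generated subgroup of $\G$. Balls and growth rates are measured in a word metric of $\H$ itself, which may be distorted in~$\G$. The standing assumption of Section~\ref{S:Proofs} was the following.

\medskip\noindent{\bf Condition $(*)$ } The group $\H$ contains
\begin{itemize}
\item two independent pseudo-Anosov elements, and
\item infinitely many elements which are not pseudo-Anosov.
\end{itemize}

When $(*)$ fails, the counting problem is degenerate. By \cite[Theorem~1.1]{OsinAH}, either $\H$ is virtually cyclic, or it has no pseudo-Anosov element, or all but finitely many of its elements are pseudo-Anosov.

\begin{example}
By Thurston's construction, $(*)$ holds whenever $\H$ contains non-trivial powers of the Dehn twists along two curves which fill $\Sigma$. This covers
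\begin{itemize}
\item subgroups of finite index in $\G$,
\item the Torelli group in genus at least three, and its subgroups of finite index,
\item all other finitely generated subgroups considered in~\cite{CW}.
\end{itemize}
\end{example}

\begin{theorem}\label{T:sub}
Suppose that $\H$ satisfies Condition~$(*)$, and fix any finite generating set of $\H$. Let $\N$ be its set of non-pseudo-Anosov elements, $h=\omega(\H)$, and $\hr=\sup_\alpha\omega(\Stab_\H(\alpha))$. Then $|B(R)|$ is comparable to $e^{hR}$, and
$$
\lim_{R\to\infty}\ \frac1R\,\log\frac{|\N\cap B(R)|}{|B(R)|}\ =\ -\min\Big\{\frac h2,\ h-\hr\Big\}.
$$
If $\hr<h/2$, then $|\N\cap B(R)|$ is comparable to $\sqrt{|B(R)|}$.
\end{theorem}

\begin{proof}
Theorems~\ref{T:slow} and~\ref{T:product} and Corollary~\ref{C:main} were proved in this generality. Distortion does no harm, because the elements with $|g|_\G<\eta|g|$ were counted separately in the proof of~\eqref{E:h0}. There may be infinitely many $\H$-orbits of curves, but each application of Lemma~\ref{L:cheap} involves only finitely many curves.
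\end{proof}

It remains to show that both terms of the minimum occur.

\begin{proposition}\label{P:both}
Suppose that $\H$ satisfies Condition~$(*)$, and let $S$ be a finite symmetric generating set.
\begin{enumerate}
\item The set $S$ is contained in a finite generating set for which $\hr<h/2$.
\item If some curve stabiliser in $\H$ contains a non-abelian free group, as is the case for $\H=\G$, then $S$ is contained in finite generating sets for which $\hr>h/2$ and $h-\hr$ is arbitrarily small.
\end{enumerate}
\end{proposition}

\begin{proof}
For (2), add to $S$ a basis of a free subgroup of rank $k$ of the stabiliser, together with the inverses. Then $\log(2k-1)\le\hr\le h\le\log(2k+|S|)$, and we let $k$ tend to infinity.

For (1), we follow the method of isolated components used in~\cite{DGO}. Let $f\in\H$ be pseudo-Anosov, and let $E$ be the stabiliser in $\H$ of $\{f^+,f^-\}$. This group is virtually cyclic, and its orbit map to $\CC$ is a quasi-isometric embedding. For every $t$, the $t$-neighbourhoods of $uEo$ and $u'Eo$ have intersection of uniformly bounded diameter when $uE\ne u'E$; see \cite[Proposition~6]{BF} and \cite[Section~6.1]{DGO}. So there is $a>\max\{D,\Lambda\}$ with the following property: if a geodesic with endpoints in $uEo$ and a geodesic with endpoints in $u'Eo$ run together for length $a$, then $uE=u'E$.

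Let $T$ be a finite symmetric generating set of $E$ containing $1$, and put $S_k=S\cup T^k$. Cut a geodesic word over $S_k$ into \emph{syllables}: the maximal subwords with all letters in $E$, which we call $E$-syllables, and the remaining single letters. As a path in the Cayley graph, each $E$-syllable stays in one left coset of $E$.

We claim that for large $k$ these cosets are distinct. If not, choose two $E$-syllables in the same coset, with the subword between them as short as possible. This subword has some length $m\ge2$, and represents an element $w\in E$. The images in $\CC$ of its syllables, closed up by one side of length $\|w\|$, form a polygon with at most $m+1$ sides. The sides coming from letters outside $E$ are shorter than $a$, and by minimality the other sides belong to distinct cosets. So no two sides run together for length $a$, and Theorem~\ref{T:Ol} gives $\|w\|\le10^3a(m+1)$. Thus $w\in T^{C_1m}$, for an integer $C_1$ independent of $k$. If $k\ge2C_1$, then $w$ is a product of $\lceil m/2\rceil<m$ letters of $S_k$. This contradiction proves the claim.

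Now let $k$ be large, and let $g\in\Stab(\alpha)$ have $S_k$-length at most $n$. Apply Theorem~\ref{T:Ol} to the syllables of a geodesic word for $g$, with the side $[go,o]$ in the second class. After padding with trivial factors, we get $g=z_1\cdots z_n$ with $z_i\in S\cup E$ and
$$
\sum_i\|z_i\|\ \le\ \sigma_n:=10^3\big(a(n+1)+2d(o,\alpha)\big).
$$
The sum $\Xi=\sum_{z\in S\cup E}e^{-\|z\|}$ is finite, and the number of such products is at most $e^{\sigma_n}\Xi^n$. Hence $\hr\le10^3a+\log\Xi$ for $S_k$, a bound independent of $k$.

On the other hand, the set $\F$ and the constant $C$ of Theorem~\ref{T:product} do not depend on the generating set, and $|(T^k\F)^n|\ge(|T^k|/C)^n$. If the elements of $\F$ have $S$-length at most $r$, then the growth rate of $\H$ for $S_k$ is at least $\log(|T^k|/C)/(r+1)$. This tends to infinity with $k$, which proves~(1).
\end{proof}

\begin{remark}
When $\hr\ge h/2$, our arguments give the exponential rate of $|\N\cap B(R)|$ but not its subexponential factor. They also do not decide which of the two cases applies to a given standard generating set, such as that of Humphries.
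\end{remark}

%======================================

\end{document}
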